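\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,textwidth=6.8in,textheight=9in,centering]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{model}[theorem]{Computational model}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\numberwithin{equation}{section}

\title{Kadison--Singer for Superquadratic Losses:\\
Polynomial-Time Signings and Sparsifiers Without Logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F(y)=\sum_{i=1}^N f_i(|\ip{a_i}{y}|)$ on $\R^n$, where each loss
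grows at a rate between $t^\theta$ and $t^p$. Suppose that $\theta>2$
and that every summand is at most $\delta$ on the unit ball. We show
that the summands can be signed with error $O(\delta^{1/2-\gamma})$ on
the part of the ball where $F\le1$, for any fixed $\gamma>0$ and with
no dependence on $n$ or $N$. A randomized algorithm finds the signs
with polynomial work in a real-arithmetic model.

The proof adapts the concave power source and the reserve walk of
Kathuria's higher-rank Kadison--Singer theorem. We give each constraint
its own exponent and make the walk subgaussian. A covering theorem
supplies the constraints: it assembles every vector of a Euclidean
ball with bounded $\ell_p$ image from patterns, few of which pass
through any one coordinate.

As an application, for all $\theta>0$ and $p>2$ we compute a
reweighting with $O(n^{p/2}\varepsilon^{-2-\gamma})$ terms that
approximates $F$ to within $\varepsilon$ on $\{F\le1\}$. This gives
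polynomial-time $\ell_p$ subspace embeddings with the optimal
dependence on $n$ for every real $p>2$, and the same size for Orlicz
norms and nonconvex losses.
\end{abstract}

\section{Introduction}
A sum of small squares of linear forms can be split into two nearly
equal halves \cite{mss}, and the split can be computed efficiently
\cite{ej,k2}. For $p$th powers with $p>2$, an analogous partition
theorem and sparsifiers with $O_\varepsilon(n^{p/2})$ terms were
recently shown to exist \cite{ew,pt}. Unless $p$ is even, however,
such a sum is not a quadratic form in tensor powers, and an algorithm
has no eigenvalue to monitor. The polynomial-time constructions known
to us lose a factor $\log n$. We remove that factor, for powers and
for all losses of polynomial growth.

Let $0<\theta\le p$. A nonzero function $f:[0,\infty)\to[0,\infty)$
has \emph{growth $(\theta,p)$} if
\begin{equation}\label{eq:growth}
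 \lambda^\theta f(t)\le f(\lambda t)\le\lambda^pf(t)
 \qquad(\lambda\ge1,\ t\ge0).
\end{equation}
Such a function is an increasing bijection of $[0,\infty)$; it need
not be convex or differentiable. Given $a_1,\ldots,a_N\in\R^n$ and
losses $f_1,\ldots,f_N$ of growth $(\theta,p)$, put
$F(y)=\sum_if_i(|\ip{a_i}y|)$. We write $|y|$ for the Euclidean norm.

\begin{theorem}[Superquadratic signing]\label{thm:main}
Let $2<\theta\le p$ and $\gamma>0$. If $f_i(|a_i|)\le\delta\le1$ for
all $i$, there are signs $\chi_i\in\{-1,1\}$ such that
\[
 \Bigl|\sum_i\chi_if_i(|\ip{a_i}y|)\Bigr|\le C\delta^{1/2-\gamma}
 \qquad\text{whenever }|y|\le1\text{ and }F(y)\le1.
\]
In Model~\ref{model}, a randomized algorithm finds such signs with
probability at least $2/3$ and work polynomial in $N,n$.
\end{theorem}

\begin{theorem}[Sparsification]\label{thm:sparse}
Let $0<\theta\le p$, $p>2$, $\gamma>0$, and $0<\varepsilon<1$. There
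are weights $\lambda_i\ge0$, at most $Cn^{p/2}\varepsilon^{-2-\gamma}$
of them nonzero, such that
\[
 \Bigl|\sum_i\lambda_if_i(|\ip{a_i}y|)-F(y)\Bigr|\le\varepsilon
 \qquad\text{whenever }F(y)\le1.
\]
In Model~\ref{model}, a randomized algorithm finds such weights with
probability at least $2/3$ and work polynomial in $N,n$.
\end{theorem}

The parameters $\theta,p,\gamma$ are fixed, and constants and
polynomials may depend on them. The factor $n^{p/2}$ is optimal
already for $f_i(t)=t^p$, by the bound on Euclidean sections of
$\ell_p^N$ \cite{bdgjn}. Our argument does not reach $\gamma=0$.

\begin{model}[Arithmetic and loss primitives]\label{model}
We charge one unit for a real arithmetic operation, a comparison, a
scalar exponential or logarithm, a uniform random number, an evaluation
of $f_i$ or $f_i^{-1}$, and a symmetric eigendecomposition. The convex
programs that occur are needed only to inverse-polynomial accuracy,
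which the ellipsoid method provides with polynomial work.
\end{model}

\subsection{Local rank and the power source}

Kathuria \cite{k3} signs positive semidefinite matrices of rank at
most $r$ and norm at most $\varepsilon$, summing to the identity, with
error $O(\sqrt{\varepsilon\log(2r)})$. What is paid for is the number
of directions touched by one label, and the payment is logarithmic.
The mechanism is a source $(\operatorname{Tr}M)^\beta M^{1-\beta}$
with $\beta\asymp1/\log(2r)$. Its concavity limits the response of an
optimizing density, a reserve pays for that response, and a record of
the spent reserve forces the unfinished mass to shrink.

We apply this mechanism to linear constraints $g\in\R^N$ of many
different complexities. Each has a price $q_g$ and an exponent
$\beta_g=1/q_g$, and the rank hypothesis becomes
\begin{equation}\label{eq:kraft}
 \sum_{g:\,g_i\ne0}e^{-q_g}\le1\qquad\text{for every }i.
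\end{equation}
The resulting walk gives $|\ip g\chi|=O(\sqrt{q_g}\,|g|)$. We also
randomize it so that its output is subgaussian. Constraints of price
above $\log N$ then hold without being examined, and by
\eqref{eq:kraft} at most $N^2$ others remain.

The main task is to find such constraints for a nonlinear sum. Let
$|u_i|\le1$ and $|y|^2\le d$. The perceptron algorithm describes the
numbers $\ip{u_i}y$ to constant accuracy by naming $d$ indices, at a
cost of $d\log N$. Theorem~\ref{thm:nets} shows that when
$\sum_i|\ip{u_i}y|^p\le k$, the description can be cut into patterns
satisfying \eqref{eq:kraft}, of total price $O(k^\gamma d)$.
Superquadratic growth absorbs the factor $k^\gamma$ when the scales
are summed.

\subsection{Related bounds and borrowed tools}

For $p>2$, sampling by Lewis weights gives
$O_\varepsilon(n^{p/2}\log n)$ terms in polynomial time \cite{blm,cp}.
Schechtman \cite{sch} removed the logarithm for even $p$, by a
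constructive reduction to spectral sparsification \cite{bss}.
Sparsifiers without a logarithm were shown to exist by Reis and
Rothvoss for $p=1$ \cite{rr}, by Dai and Kosov for $p<2$ \cite{dk},
and by Pellegrino and Teixeira for $p>2$ \cite{pt}. The preprint
\cite{ew} proves a $p$th moment analogue of the two-set partition
theorem and deduces discretization with equal weights. These last two
papers are the closest to ours, and we claim no improvement of their
existence bounds for pure powers. What we add is the algorithm and
the passage to general losses.

For general losses, Jambulapati, Lee, Liu, and Sidford \cite{jlls}
obtain nearly linear sparsifiers under growth conditions that allow
powers up to two. Musco, Musco, Woodruff, and Yasuda \cite{mmwy} give
sampling bounds for $M$-estimators and Orlicz norms of polynomial
growth, with logarithmic or larger overhead. To our knowledge, in this
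generality even the existence assertions above are new.

The potential, reserves, and epochs in Sections~\ref{sec:state}
and~\ref{sec:walk} are adapted from the diagonal case of \cite{k3}.
If the logarithm of the support size is added to each price, the local
lemma also gives the bound on $|\ip g\chi|$; compare \cite{harvey}.
The choice of step covariance follows Bansal, Dadush, and Garg
\cite{bdg}. Enforcing a polynomial core of constraints and leaving the
others to randomness is an idea of Haeupler, Saha, and Srinivasan
\cite{hss}. We count connected supports as Bilu and Linial do
\cite{bl}, and Section~\ref{sec:sparse} uses the leverage reweighting
of Cohen et al.\ \cite{clmmps}.

\paragraph{Organization.}
Sections~\ref{sec:state} and~\ref{sec:walk} sign families of linear
constraints. Section~\ref{sec:nets} proves the covering theorem and can
be read independently. Section~\ref{sec:signing} combines the two to
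prove Theorem~\ref{thm:main}, and Section~\ref{sec:sparse} treats
sparsification.

\section{State and potential}\label{sec:state}

A \emph{priced family} is a finite indexed family $\mathcal G$ of
vectors in $\R^N$ with prices $q_g\ge2$ satisfying \eqref{eq:kraft}.
Zero vectors are ignored. The family is \emph{explicit} if its members
of price at most $\log N$ can be listed with work polynomial in $N,n$.

\begin{theorem}[Signing with mixed exponents]\label{thm:walk}
Given a priced family, a randomized algorithm with work polynomial in
$N+|\mathcal G|$ returns $\chi\in\{-1,1\}^N$ such that, for an
absolute constant $C$,
\[
 |\ip g\chi|\le C\sqrt{q_g}\,|g|\quad(g\in\mathcal G),\qquad
 \E e^{\ip v\chi}\le e^{C(1+|v|^2)}\quad(v\in\R^N).
\]
The first bound holds for every outcome.
\end{theorem}

\begin{corollary}\label{cor:explicit}
For an explicit priced family, polynomial work suffices to find signs
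with $|\ip g\chi|\le C'\sqrt{q_g}\,|g|$ for all $g$, with failure
probability at most $1/(7N)$.
\end{corollary}
\begin{proof}
Apply the theorem to the members of price at most $\log N$. For any
other member, take $v=\pm\sqrt{q_g}\,g/|g|$. When $C'$ is large,
Markov's inequality bounds its failure probability by
$e^{-4q_g}\le e^{-2}N^{-2}e^{-q_g}$. By \eqref{eq:kraft},
$\sum_ge^{-q_g}\le N$.
\end{proof}

\subsection{The data of an epoch}

Fix $R=10^5$ and $T=1+N+3|\mathcal G|$. An epoch starts from
coefficients $x_i^0\in(-1,1)$ and a priced family with
\begin{equation}\label{eq:small}
 |g|\le1,\qquad g_i^2\le\frac1{Rq_g}.
\end{equation}
Only indices at which some $g$ is nonzero take part. Each has a
coefficient $x_i\in[-1,1]$, a counter $s_i\in[0,R]$, and a reserve
$c_i$. We keep $c_i=20(R-s_i)$ while $|x_i|<1$, and $c_i=0$ once
$|x_i|=1$. Initially $x=x^0$ and $s=0$. An index is \emph{active} if
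$c_i>0$.

Each $g$ contributes three rows $r$. They share the weights
$\omega_{ri}=g_i^2$, the price $q_r=q_g$, and the exponent
$\beta_r=1/q_g$. Their centers $H_r$ are
\begin{equation}\label{eq:centers}
 \frac{\ip g{x-x^0}}{\sqrt{q_g}},\qquad
 -\frac{\ip g{x-x^0}}{\sqrt{q_g}},\qquad
 \sum_ig_i^2\bigl((x_i^0)^2-x_i^2+s_i\bigr).
\end{equation}

\subsection{One exponent for each row}

For a probability vector $z$ on the rows, define
\[
 \pi_i=\sum_r\omega_{ri}z_r,\qquad
 \Omega_{ri}=(\omega_{ri}z_r)^{1-\beta_r}\pi_i^{\beta_r},\qquad
 \Omega_r=\sum_ic_i\Omega_{ri}.
\]
Note that $\Omega_{ri}\ge\omega_{ri}z_r$. The potential is
\begin{equation}\label{eq:potential}
 \mathcal E(x,s,c)=\max_z\Bigl\{\sum_rz_rH_r
   +2\sum_r\sqrt{z_r\Omega_r}+2T^{-1/2}\sum_r\sqrt{z_r}\Bigr\}.
\end{equation}

\begin{lemma}[Basic bounds]\label{lem:basic}
We have $\max_rH_r\le\mathcal E$, and initially $\mathcal E\le9902$.
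The potential is nondecreasing in each reserve and $1$-Lipschitz in
the maximum norm of the centers. Its maximizer is unique and positive.
If the positive reserves are at least $T^{-O(1)}$, its derivatives of
order at most three in the centers and the positive reserves are
bounded by $T^{O(1)}$.
\end{lemma}
\begin{proof}
The lower bound, monotonicity, and the Lipschitz property are immediate
from \eqref{eq:potential}. For $u\ge0$ we have
$u^{1-1/q}\le e(u+e^{-q})$, as one sees by comparing $u$ with
$e^{-q}$. Take $u=\omega_{ri}z_r/\pi_i$ and use \eqref{eq:kraft} to get
$\sum_r\Omega_{ri}\le4e\pi_i$. Since $\sum_i\pi_i\le1$,
Cauchy--Schwarz bounds the initial value by $2\sqrt{80eR}+2\le9902$.

Weighted geometric means are concave and increasing, so the objective
is concave. The last term makes it strongly concave with modulus
$T^{-1/2}/2$, and its infinite slope at zero keeps the maximizer
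positive. The implicit function theorem gives smoothness.

By homogeneity, the Lagrange multiplier of $\sum_rz_r=1$ is at most
$\mathcal E$. The middle term has nonnegative partial derivatives, so
stationarity gives $(Tz_r)^{-1/2}\le\mathcal E-H_r$. Hence
$z_r\ge T^{-O(1)}$. Along a line with $|\dot z_r|\le Lz_r$ and
$|\dot c_i|\le Lc_i$, the $j$th derivative of $\sqrt{z_r\Omega_r}$ is
$O(L^j)$ times its value for $j\le3$. Indeed, this property passes to
sums, to products of two factors, and to powers with exponent in
$[0,1]$. The objective therefore has polynomially bounded derivatives.
Differentiating the stationarity equation and using strong concavity
transfers these bounds to $\mathcal E$.
\end{proof}

\section{The response and the finite walk}\label{sec:walk}

There are two ways to move. \emph{Preparing} an active index by $\eta$
lowers $c_i$ by $\eta$ and raises $s_i$ by $\eta/20$. A \emph{step} by
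a vector $h$ on the active indices leads to the value
\[
 \varphi(h)=\mathcal E\bigl((x_i+h_i)_i,\ (s_i+h_i^2)_i,\
                       (c_i-20h_i^2)_i\bigr).
\]
Under a step, the center $H_r$ changes by a linear function
$\sum_i\phi_{ri}h_i$, where $\phi_{ri}$ is $\pm g_i/\sqrt{q_g}$ or
$-2x_ig_i^2$. By \eqref{eq:small}, $q_r\phi_{ri}^2\le\omega_{ri}$.

\subsection{A large subspace of descent}

\begin{lemma}[The source pays for the response]\label{lem:curvature}
Suppose that $m$ indices are active and that no preparation has
negative derivative. Then $\nabla^2\varphi(0)$ is negative
semidefinite on a subspace of dimension greater than $m/2$.
\end{lemma}
\begin{proof}
Evaluate everything at the maximizer. Sums run over active indices and
over rows with $\Omega_r>0$. Put
\[
 Z_r=\sqrt{z_r/\Omega_r},\quad
 \tau_i=\sum_rZ_r\Omega_{ri},\quad
 \mu_{ri}=c_iZ_r\Omega_{ri},\quad
 \mu_r=\sum_i\mu_{ri}=z_r/Z_r.
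\]
Then $\tau_i=\partial\mathcal E/\partial c_i$. The derivative of a
preparation is at most $\pi_i/20-\tau_i$, so the hypothesis implies
$c_i\tau_i^2/\pi_i^2\le R/20$.

Vary the density by $\dot z_r=z_rv_r$, and let
$\bar v_i=\sum_r\omega_{ri}z_rv_r/\pi_i$. Then
$\ddot\Omega_{ri}=-\beta_r(1-\beta_r)\Omega_{ri}(v_r-\bar v_i)^2$.
All other second-order terms in the density are nonpositive.
Maximizing the second variation over the density gives
\begin{equation}\label{eq:response}
 \nabla^2\varphi(0)[h,h]\le\sup_v\Bigl\{2\sum_r(\mathsf Dh)_rv_r
  -\frac12\sum_{r,i}\beta_r\mu_{ri}(v_r-\bar v_i)^2\Bigr\}
  -40\norm h^2.
\end{equation}
Here we use the following maps and norms:
\begin{gather*}
 (\mathsf Dh)_r=z_r\sum_i\phi_{ri}h_i,\qquad
 (\mathsf S\xi)_r=\sum_i\frac{\omega_{ri}z_r}{\pi_i}\xi_i,\qquad
 (\mathsf PU)_i=\sum_r\frac{\mu_{ri}}{\mu_r}U_r,\\
 \norm h^2=\sum_i\tau_ih_i^2,\qquad
 \norm\xi^2=\sum_i\frac{\xi_i^2}{c_i\tau_i},\qquad
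 \norm U^2=\sum_r\frac{q_rU_r^2}{\mu_r}.
\end{gather*}
Since $\sum_r\mu_{ri}=c_i\tau_i$, Cauchy--Schwarz shows that
$\mathsf P$ is a contraction. Also
\[
 \norm{\mathsf De_i}^2\le\sum_r\omega_{ri}z_rZ_r\le\tau_i,\qquad
 \norm{\mathsf Se_i}^2\le\frac{\tau_i}{R\pi_i^2}
                  \le\frac1{20c_i\tau_i}.
\]
The squared Hilbert--Schmidt norms of $\mathsf D$ and $\mathsf S$ are
thus at most $m$ and $m/20$. Each of the inequalities
$\norm{\mathsf Dh}\le2\norm h$ and $\norm{\mathsf S\xi}\le\norm\xi/2$
holds on a subspace of codimension less than $m/4$.

Within these two subspaces, impose the $m$ equations $\xi=\mathsf PU$,
where $U=\mathsf Dh+\mathsf S\xi$. The solutions $(h,\xi)$ form a space
of dimension greater than $m/2$. They satisfy
$\norm U\le2\norm h+\norm U/2$, so $\norm\xi\le\norm U\le4\norm h$. In
particular, $h$ determines $\xi$. For each solution,
\[
 \sum_r(\mathsf Dh)_rv_r=\sum_rU_rv_r-\sum_i\xi_i\bar v_i
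  =\sum_{r,i}\mu_{ri}\frac{U_r}{\mu_r}(v_r-\bar v_i).
\]
Completing squares bounds the supremum in \eqref{eq:response} by
$2\norm U^2\le32\norm h^2$.
\end{proof}

\begin{lemma}[Step covariance, after \cite{bdg}]\label{lem:cov}
If $L\subseteq\R^m$ is a subspace of dimension at least $m/4$, there
is $\Sigma\succeq0$ of trace one, with range in $L$, such that
$\Sigma\preceq8\diag\Sigma$.
\end{lemma}
\begin{proof}
Let $G\succeq0$. After its nonzero diagonal entries are scaled to one,
its trace is at most $m$. So $8\diag G-G$ has fewer than $m/8$ negative
eigenvalues, and its form is nonnegative at some unit vector $h\in L$.
Equivalently, $\ip G{8\diag(hh^\top)-hh^\top}\ge0$. The minimax theorem
gives one $\Sigma$ that works for all $G$.
\end{proof}

\subsection{Running an epoch}

Let $\zeta=1/(RT^3)$, and let $\eta\le\zeta/40$ be a sufficiently small
inverse power of $T$. By Lemma~\ref{lem:basic}, concave maximization
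and finite differences compute the first two derivatives of either
move with error at most $\eta^2$ in norm. While an index is active,
perform the first of the following operations that applies.
\begin{enumerate}[leftmargin=2em]
\item If an active $i$ has $1-|x_i|\le\zeta$, round $x_i$ to the nearer
sign and set $c_i=0$.
\item If an active $i$ has $c_i\le\zeta$, or is one of at most four
active indices, set $s_i=R$ and $c_i=0$.
\item If some preparation has computed derivative at most $\eta$,
prepare that index by $\eta$.
\item Take the span of the eigenvectors of the computed Hessian of
$\varphi$ with eigenvalue at most $\eta^2$. Let $L$ be its intersection
with the orthogonal complement of the computed gradient. Compute
$\Sigma\succeq0$ of trace one, with range in $L$ and
$\Sigma\preceq8\diag\Sigma+\zeta I$. Choose a unit eigenvector $h$ of
$\Sigma$ with probability equal to its eigenvalue, give it a random
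sign, and step by $\eta h$.
\end{enumerate}
When the last operation is reached, Lemma~\ref{lem:curvature} applies
and $m\ge5$. Thus $\dim L>m/2-1\ge m/4$, and $\Sigma$ exists by
Lemma~\ref{lem:cov}.

\begin{lemma}[A finished epoch]\label{lem:epoch}
The epoch takes polynomial work and at most $RN/\eta^2$ steps. At its
end, every $g$ satisfies
\[
 |\ip g{x-x^0}|\le10^4\sqrt{q_g},\qquad
 \sum_{|x_i|<1}g_i^2\le\frac14.
\]
\end{lemma}
\begin{proof}
A step adds $\eta^2$ to $\sum_is_i\le RN$, and a preparation adds
$\eta/20$. By Taylor's theorem, they raise $\mathcal E$ by at most
$T^{O(1)}\eta^3$ and $T^{O(1)}\eta^2$, respectively. For small $\eta$
the total is at most one. Each of the first two operations costs at
most $2\zeta$, except that the last four indices may cost $1/2$ each,
by \eqref{eq:small}. So all final centers are at most $10^4$. A
coordinate that is still fractional has $s_i=R$, whence
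\[
 R\sum_{|x_i|<1}g_i^2\le\sum_ig_i^2(1-x_i^2+s_i)\le1+10^4.\qedhere
\]
\end{proof}

\subsection{Completing the signing}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Normalize $|g|=1$ and start from $x=0$. For each $g$ we track a set
$J_g$ of fractional indices, initially those with $|g_i|\ge1/N$. The
other entries contribute at most one to $|\ip g\chi|$.

Before epoch $j=0,1,\ldots$, we have $\sum_{i\in J_g}g_i^2\le4^{-j}$.
Stop tracking the entries with $g_i^2>4^{-j}/(Rq_g)$. Their absolute
values sum to at most $2^{-j}\sqrt{Rq_g}$, and their later contribution
is at most twice this. Run the epoch on the restrictions of $2^jg$ to
$J_g$, and then stop tracking the finished indices.
Lemma~\ref{lem:epoch} maintains the invariant. After at most
$1+\log_2N$ epochs nothing is tracked. Round the remaining coordinates
independently, preserving their means. The errors form a geometric
series with sum $O(\sqrt{q_g})$.

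For the second bound, first let $\norm v_\infty\le1/200$, and put
$\Phi(x)=\ip vx+100\sum_iv_i^2(1-x_i^2)$. A step changes $\Phi$ by
\[
 Y=\eta\ip{v'}h-100\eta^2\sum_iv_i^2h_i^2,\qquad|v_i'|\le2|v_i|.
\]
Write $S=\sum_iv_i^2\Sigma_{ii}$. Conditionally on the past,
$\E Y=-100\eta^2S$ and $\E Y^2\le\eta^2(33S+4\zeta|v|^2)$. As
$|Y|\le1$, we get $\E e^Y\le1+\E Y+\E Y^2\le1+4\zeta\eta^2|v|^2$. The
product of these factors over all steps is at most $e^{4|v|^2}$.
Rounding near a sign changes $\Phi$ by at most one in total. By
Hoeffding's lemma, the final rounding contributes a factor
$e^{|v|^2/2}$. Since $\ip vx\le\Phi(x)$, we obtain
$\E e^{\ip v\chi}\le e^{1+105|v|^2}$. For general $v$, each entry with
$|v_i|>1/200$ adds at most $200v_i^2$ to $\ip v\chi$.
\end{proof}

\section{Local nets}\label{sec:nets}

A \emph{local $\eta$-net} for $\mathcal Y\subseteq\R^N$, of price $P$
and width $W$, is a priced family with the following two properties.
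Its members have at most $W$ nonzero entries. Each $w\in\mathcal Y$ has
a \emph{cover}: a subfamily of total price at most $P$ in which every
member is within $\eta$ of $w$ on its own support, while
$|w_i|\le\eta$ outside all these supports.

Let $u_1,\ldots,u_N\in\R^n$ have norm at most one. Write
$(Ay)_i=\ip{u_i}y$ and $p'=p/(p-1)$.

\begin{theorem}[Local nets]\label{thm:nets}
Let $p>2$, $\gamma>0$, and $1\le d\le k$. The set
$\{Ay:|y|^2\le d,\ \norm{Ay}_p^p\le k\}$ has an explicit local $3$-net
of price $Ck^\gamma d$ and width $k$.
\end{theorem}

We show that large coordinates which cannot be covered cheaply force
$|y|$ to be large. The witness is a sum of nearly orthogonal vectors,
each correlated with $y$. To make them nearly orthogonal we subtract
vectors $A^\top c$ with $\norm c_{p'}$ small, which H\"older's
inequality makes almost invisible to $y$. When this fails, one group of
coordinates points to another, and the two can be named together.

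We repeatedly use the \emph{perceptron step}. If $|\ip{u_j}{y-z}|>1$,
then adding one of $\pm u_j$ to $z$ lowers $|y-z|^2$ by at least one.

\subsection{Filters}

Fix integers $t\ge3$ and $D\ge2t$. For $V\subseteq[N]$, an \emph{atom}
is a vector $A^\top c$, where $\norm c_{p'}\le1$ and $c$ is supported
on at most $D$ indices of $V$. Atoms have norm at most $D$. Let
$\mathcal C(V)$ be their convex hull, and put $L_r=2^{-r}e^{-t}$.

\begin{lemma}[Filtering a vector]\label{lem:filter}
Let $|v|\le1$. With work polynomial in $N,n,D$ one can find
$\nu^r\in L_r\mathcal C(V)$ for $1\le r\le t$, each formed from at
most $4D^4$ atoms, with the following properties. Put $z^r=v-\nu^r$ and
$\sigma^r=\max_{w\in L_r\mathcal C(V)}|\ip{z^r}w|$. Then $|z^r|\le1$,
$\sum_r\sigma^r\le2$, and
\begin{equation}\label{eq:tail}
 \norm{(Az^r)|_I}_p\le e^{2t}\qquad(I\subseteq V,\ |I|\le D).
\end{equation}
\end{lemma}
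\begin{proof}
Run the Frank--Wolfe iteration from $\nu=0$. While an atom $w$ has
$\ip{v-\nu}{L_rw-\nu}>1/D$, add $(L_rw-\nu)/(4D^3)$ to $\nu$. The best
atom is found by sorting the entries of $A(v-\nu)$. Each update lowers
$|v-\nu|^2$ by at least $1/(4D^4)$.

At termination, $\ip{z^r}{\nu^r}\ge\sigma^r-1/D$. Set $\nu^{t+1}=0$.
Since $\ip{z^r}{\nu^{r+1}}\le\sigma^r/2$,
\[
 |z^{r+1}|^2\ge|z^r|^2+2\ip{z^r}{\nu^r-\nu^{r+1}}
            \ge|z^r|^2+\sigma^r-2/D.
\]
Summing gives $\sum_r\sigma^r\le2$. By duality, the left side of
\eqref{eq:tail} is at most $\sigma^r/L_r\le2^{t+1}e^t$.
\end{proof}

\subsection{Sharing the coordinates}

We shall filter many vectors, and no coordinate may be used too often.
The next lemma chooses their sets $V$.

\begin{lemma}[Balanced order]\label{lem:order}
Let $(S_b)_{b\in\mathcal B}$ be finitely many nonempty subsets of
$[N]$, with every index in at most $\Delta$ of them. For each $b$ and
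$V\subseteq[N]$, let $U(b,V)$ be a subset of $V$ of size at most $W$.
Using at most $2|\mathcal B|$ evaluations of $U$, one can find a linear
order on $\mathcal B$ and sets $V_b$ such that, with $U_b=U(b,V_b)$,
\[
 S_{b'}\cup U_{b'}\subseteq V_b\qquad\text{whenever }b\preceq b',
\]
and every index lies in $O(\Delta W^2\log(2\Delta W))$ of the sets
$U_b$.
\end{lemma}
\begin{proof}
Take $\Delta,W$ to be positive integers. Put $\rho=12W$,
$B=\rho^2\Delta$, and $g=\lceil\log_2B\rceil$. Each index $j$ has an
integer depth $h_j$, initially zero. To \emph{process} $b$, set
\[
 \lambda_b=\max_{j\in S_b}h_j,\qquad
 V_b=\{j:h_j\le\lambda_b\},\qquad U_b=U(b,V_b).
\]
Record a use at level $\lambda_b$ of each $j\in U_b$. If this is its
$B$th use at that level, raise $h_j$ to $\lambda_b+1$. Otherwise raise
$h_j$ to $\lambda_b-g$ if it is smaller. Depths never decrease, so an
index is used at most $B$ times at each level. Continue while some $b$
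is unprocessed, or has $h_j>\lambda_b$ for some $j\in S_b$, or has
$h_j>\lambda_b+1$ for some $j\in U_b$; process any such $b$ next.

Give weight $\rho^\lambda$ to a processing at level $\lambda$, and
weight $\rho^h$ to a raise to depth $h$. Let $P$ and $P'$ be the
respective total weights at any moment. The two rules for raising give
\[
 P'\le PW(\rho/B+\rho^{-g})\le P/(6\Delta).
\]
First processings at level zero have total weight at most
$|\mathcal B|$. Charge the first processing of $b$ at a level
$\lambda\ge1$ to the raise that brought some $j\in S_b$ to $\lambda$.
A repeated processing at level $\lambda$ occurs because an index $j$
of the previous $U_b$ was raised to at least $\lambda+2$. Charge it to
that raise; it accounts for one use of $j$ at level $\lambda$. A raise
to depth $h$ is then charged at most
$\Delta\rho^h+2B\rho^{h-2}=3\Delta\rho^h$. Hence
$P\le|\mathcal B|+P/2$, and the procedure stops after at most
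$2|\mathcal B|$ processings.

Order $\mathcal B$ by decreasing final level, and break ties by the
time of the last processing. If $b\preceq b'$ have the same level, then
$S_{b'}\cup U_{b'}\subseteq V_{b'}\subseteq V_b$. Otherwise all indices
of $S_{b'}\cup U_{b'}$ have final depth at most
$\lambda_{b'}+1\le\lambda_b$, so they belong to $V_b$. Finally,
$j\in U_b$ implies $h_j-1\le\lambda_b\le h_j+g$. Thus $j$ lies in at
most $(g+2)B$ final sets.
\end{proof}

\subsection{Cells and tests}\label{sec:cells}

Fix an integer $J\ge10/\gamma$ and put $\alpha=1/J$. Increasing $k$ by
a constant factor, assume that $k=\Lambda^J$ for a sufficiently large
power of two $\Lambda$. Put $\ell=1+\log_2k$. We use freely that
$\Lambda^\alpha$ exceeds any fixed power of $\ell$. For dyadic
$m\le k$, let
\[
 s(m)=m^{1+\alpha}\le\Lambda m.
\]

A \emph{cell} $Q$ has a dyadic order $m$, a nonempty core
$G(Q)\subseteq[N]$ of size at most $m$, and a halo
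$H(Q)\supseteq G(Q)$. Its ratio is $t(Q)=m/|G(Q)|$. A \emph{component}
of $Q$ is a vector $A^\top c$ with $c$ supported on $H(Q)$ and
$\norm c_{p'}\le e^{\Lambda-t(Q)}$. By induction on dyadic $m\le k$, we
construct the cells of order $m$ and a list of \emph{tests} for every
$m$-set, so that the following hold.
\begin{enumerate}[label=(C\arabic*),leftmargin=3em]
\item Each halo of order $m$ has at most $e^{3s(m)}$ elements, and each
index lies in at most $e^{3s(m)}$ halos of order $m$.
\item An $m$-set $G$ has at most $e^{s(m)}$ tests. Each is a vector of
norm at most one, and is a sum of at most $m^2$ components of cells
with order at most $m$ and core inside $G$.
\end{enumerate}
The cells of order one are the singletons, each its own halo. There
are no other cells of order at most $\Lambda^4$. For $m\le\Lambda^4$,
the tests of $G$ are the vectors $\pm u_i$ with $i\in G$.

Now let $m>\Lambda^4$, $s=s(m)$, and $\kappa=s/\ell^2$. We build
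families $\mathcal F_a$ of $a$-sets for $a=1,2,4,\ldots,2m/\Lambda$.
Their members will be the cores of order $m$. Let $\mathcal F_1$
consist of all singletons, and let $\deg_a$ be the largest number of
members of $\mathcal F_a$ through an index. We shall prove
$\deg_{2a}\le e^{16\kappa}\deg_a$, so that $\deg_a\le e^s$ throughout.

\paragraph{Nodes.}
Suppose $\mathcal F_a$ is defined and $a\le m/\Lambda$. Put $t=m/a$ and
$D=\lceil e^\kappa\rceil$. The numbers $t$, $s(a)$, and $\ell$ are at
most $ma^\alpha\le s\Lambda^{-\alpha}$. Any factor
$\exp(O(ma^\alpha))$ is therefore less than $e^\kappa$.

A \emph{node} $b$ consists of a set $G_b\in\mathcal F_a$ and one of its
tests $v_b$. Let $S_b$ be the union of the halos of the cells with
order at most $a$ and core inside $G_b$. By (C1) and (C2), an index
lies in at most $e^\kappa\deg_a$ of these sets. Given $V$, apply
Lemma~\ref{lem:filter} to $v_b$. For an order $m'\le a$, define
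\[
 I_b(m')=\{j\in V:|(Az_b^r)_j|>e^{-2t-3s(m')}\text{ for some }r\}.
\]
Since $e^{p(4t+3s(m'))}<D$, the bound \eqref{eq:tail} yields
\begin{equation}\label{eq:large}
 |I_b(m')|\le te^{p(4t+3s(m'))}.
\end{equation}
Let $U(b,V)$ consist of $I_b(a)$ and the supports of all atoms used in
the vectors $\nu_b^r$. Its size is at most $e^{6\kappa}$. Apply
Lemma~\ref{lem:order}, and from now on take $V=V_b$ for the node $b$.
Each index lies in at most $e^{14\kappa}\deg_a$ of the sets $U_b$.

Make each $G\in\mathcal F_a$ a cell of order $m$, whose halo is the
union of $G$ and the sets $U_b$ with $G_b=G$. For these nodes,
$\nu_b^r$ is a component of that cell.

\paragraph{Larger cores.}
Say that $b$ \emph{sees} a cell $Q$ of order $m'\le a$ if $t(Q)\le4t$
and $H(Q)$ meets $I_b(m')$. If $b$ does not see $Q$ and
$H(Q)\subseteq V_b$, then every component $w$ of $Q$ satisfies
\begin{equation}\label{eq:unseen}
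 |\ip{z_b^r}w|\le e^{\Lambda-t(Q)}\norm{(Az_b^r)|_{H(Q)}}_p\le e^{-t}.
\end{equation}
To check this, recall that $t\ge\Lambda$ and $|H(Q)|\le e^{3s(m')}\le D$.
If $t(Q)>4t$, use \eqref{eq:tail}. Otherwise $H(Q)$ misses $I_b(m')$,
and the displayed $\ell_p$ norm is at most $e^{-2t}$.

For each node, take every list of cells that it sees whose core sizes
sum to at most $3a$. Put all $2a$-subsets of the union of these cores
into $\mathcal F_{2a}$.

A seen cell with order $m'$ and core size $a'$ has
$s(m')=a't(Q)(m')^\alpha\le4a'ta^\alpha$. By \eqref{eq:large} and (C1),
one node sees at most $\exp(O(a'ta^\alpha))$ cells of core size $a'$.
The exponent is proportional to $a'$. Summing over the $2^{O(a)}$
sequences of sizes, we find that one node contributes at most
$\exp(O(ma^\alpha))\le e^\kappa$ sets.

If $b$ contributes a set containing $j$, then $U_b$ meets the halo of a
cell of order at most $a$ whose core contains $j$. For fixed $j$, these
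halos contain at most $e^\kappa$ indices altogether. So there are at
most $e^{15\kappa}\deg_a$ such nodes, and
$\deg_{2a}\le e^{16\kappa}\deg_a$ as claimed.

\paragraph{Terminal cells.}
Let $a=2m/\Lambda$. Each $G\in\mathcal F_a$ is the core of a
\emph{terminal} cell, whose halo is the union of the members of
$\mathcal F_a$ that meet $G$. A \emph{seed} is a nonempty subset $G_0$
of a terminal core with $|G_0|\le2m/\Lambda^2$. Write $\#(G_0)$ for the
number of members of $\mathcal F_a$ containing $G_0$. The
\emph{territory} of the seed, of order $m$, is
\[
 T(G_0)=\{j:\#(G_0\cup\{j\})\ge e^{-\Lambda^3}\#(G_0)\}.
\]
It has at most $ae^{\Lambda^3}$ elements. It lies in the halo of every
terminal cell of this order whose core contains $G_0$.

Every terminal core $G$ lies in the territory of a seed
$G_0\subseteq G$. Indeed, start from one index of $G$, and keep adding
an index of $G$ that fails the displayed inequality. The count starts
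at no more than $e^s$, stays positive, and drops by a factor
$e^{\Lambda^3}$ each time. There are thus at most $m/\Lambda^2$
additions.

A \emph{word} over a territory is a sum of at most $m/\Lambda^4$
vectors $\pm u_j$ with $j$ in the territory. There are at most $e^m$
words. Since $m\le e^{\Lambda/2}$, each is a component of every
terminal cell of this order whose core contains the seed.

\paragraph{Tests.}
The tests of an $m$-set $G$ are the vectors $z/\max\{1,|z|\}$, where
$z$ is of one of two kinds. It may be a word over the territory of a
seed in a terminal core of order $m$ inside $G$. Or it may be a sum
$\sum_bz_b^r$ over nodes of order $m$, with a common size $a$, a common
$r$, and disjoint sets $G_b\subseteq G$.

The number of tests is at most
$(2e)^m+\ell m(m+1)^m\exp(s\Lambda^{-\alpha})\le e^s$. A test of the
second kind has at most $(m/a)(a^2+1)\le m^2$ components. This proves
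(C2). For each core size, the halos have size at most $m^2e^s$, and an
index lies in at most $me^{2s}$ of them. This proves (C1) and closes
the induction.

\subsection{What the tests certify}

Fix $y$ as in Theorem~\ref{thm:nets}. Let $S=\{i:|(Ay)_i|\ge1\}$, so
that $|S|\le k$. Call a territory \emph{fitted} if some word $z$ over
it has $|(Ay-Az)_j|\le1$ at all of its indices.

\begin{lemma}[A territory or a certificate]\label{lem:certificate}
Let $G\subseteq S$ have dyadic size $m$. Suppose that no terminal core
inside $G$ lies in a fitted territory of one of its own seeds. Then
some test $v$ of $G$ satisfies
\[
 \ip vy\ge w(m):=\Lambda^{-2}m^{(1-\alpha)/2}.
\]
Consequently $m\le\Lambda^5d$.
\end{lemma}
\begin{proof}
The consequence follows from $|v|\le1$ and $m^\alpha\le\Lambda$. We
prove the inequality by induction, noting that the hypothesis passes
to subsets. For $m\le\Lambda^4$, use one of the tests $\pm u_i$.

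Suppose that $G$ contains a terminal core of order $m$. This core lies
in the territory of one of its seeds, which is not fitted. The
perceptron therefore runs there for $m'=m/\Lambda^4$ steps. It produces
a word with $2\ip zy-|z|^2\ge m'$, and the corresponding test has value
at least $\sqrt{m'}/2\ge w(m)$.

Otherwise, empty a working set $G^*$, initially $G$, in rounds. In each
round, let $a$ be the largest size for which $G^*$ contains a member of
$\mathcal F_a$; thus $a\le m/\Lambda$. By induction, some node of this
size has $G_b\subseteq G^*$ and $\ip{v_b}y\ge w(a)$. Choose the first
such node in the order of Lemma~\ref{lem:order}. Take a maximal
collection of cells seen by $b$ whose cores are disjoint and lie in
$G^*$. Their core sizes sum to less than $2a$. If not, a subcollection
would have total size between $2a$ and $3a$, and would give a member of
$\mathcal F_{2a}$ inside $G^*$. Delete these cores and $G_b$ from $G^*$.

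A round deletes at most $3a$ indices. Hence, for some $a$, the number
$h$ of chosen nodes of size $a$ satisfies $t/(3\ell)\le h\le t$, where
$t=m/a$. Keep only those nodes. By Lemma~\ref{lem:filter}, some common
$r$ has $\sum_b\sigma_b^r\le2h/t\le2$.

Let $b$ be chosen before $b'$. Then $b'$ was also eligible in the round
of $b$, so $b\prec b'$ and $S_{b'}\cup U_{b'}\subseteq V_b$. By
maximality of the deleted collection, $b$ sees no cell whose core lies
in $G_{b'}$. Now (C2) and \eqref{eq:unseen} give
$|\ip{z_b^r}{v_{b'}}|\le a^2e^{-t}\le1/t$. Also
$\nu_{b'}^r\in L_r\mathcal C(V_b)$, so
$|\ip{z_b^r}{\nu_{b'}^r}|\le\sigma_b^r$. Therefore
\[
 \Bigl|\sum_bz_b^r\Bigr|^2\le h+h^2/t+2h\sum_b\sigma_b^r\le6h.
\]
H\"older's inequality gives $|\ip{\nu_b^r}y|\le e^{-t}k\le w(a)/2$. The
test formed from this sum thus has value at least $w(a)\sqrt{h/24}$.
Finally,
\[
 \frac{h\,w(a)^2}{24}\ge\frac{m\,a^{-\alpha}}{72\ell\Lambda^4}
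 \ge\frac{\Lambda^\alpha}{72\ell}\,w(m)^2\ge w(m)^2.\qedhere
\]
\end{proof}

\subsection{Covering the large coordinates}

\begin{lemma}[A profitable territory]\label{lem:profit}
If $S'\subseteq S$ and $|S'|\ge\Lambda^8d$, some fitted territory $T$,
of some order $m$, has $|T\cap S'|\ge m|S'|/(\Lambda^8d)$.
\end{lemma}
\begin{proof}
Suppose not. Retain each index of $S'$ independently with probability
$\Lambda^6d/|S'|$. A fitted territory of order $m$ retains fewer than
$m/\Lambda^2$ indices in expectation. It retains at least $2m/\Lambda$
with probability at most $(e/(2\Lambda))^{2m/\Lambda}\le e^{-2m/\Lambda}$.
There are at most $(k+1)^{2m/\Lambda^2}\le e^{m/\Lambda}$ seeds of
order $m$ inside $S'$.

Sum over $m>\Lambda^4$. With probability greater than $1/2$, no fitted
territory seeded in $S'$ retains as many indices as a terminal core of
its order. With probability greater than $1/2$, at least
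$\Lambda^6d/2$ indices are retained. When both events occur, a retained
set of dyadic size at least $\Lambda^6d/4$ contradicts
Lemma~\ref{lem:certificate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nets}]
For a territory $T$ of order $m$ and a word $z$ over it, form the
vector that equals $Az$ on $\{j\in T:|(Az)_j|\ge2\}$ and vanishes
elsewhere. Give it price $3\Lambda m$. If $j\in T(G_0)$, then $j$ and
$G_0$ lie in a common terminal core. So at most
$e^s2^me^m\le e^{2\Lambda m}$ of these vectors are nonzero at $j$. Add
the vectors $ce_j$, for integers $0<|c|\le k$, at price $\Lambda$. Then
\eqref{eq:kraft} holds.

Given $y$, start with $S'=S$ and repeatedly remove the territory
supplied by Lemma~\ref{lem:profit}. The fractions $|T\cap S'|/|S'|$ sum
to at most $1+\log k$, so the orders sum to at most
$\Lambda^8d(1+\log k)$. Use a fitting word for each territory, and one
vector $ce_j$ for each of the fewer than $\Lambda^8d$ remaining
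indices. This is a cover at accuracy $3$, of price at most
$\Lambda^{10}d\le k^\gamma d$. Its members are supported in $S$, so
vectors with support larger than the original $k$ can be discarded.

A member of price at most $\log N$ that comes from a territory has
$s(m)\le\log N$. To list these members, we carry out
Section~\ref{sec:cells} only for such orders, and form tests only for
cores. This involves $Ne^{O(s)}=N^{O(1)}$ objects.
Lemmas~\ref{lem:filter} and~\ref{lem:order} construct them with
polynomial work.
\end{proof}

\section{Signing the losses}\label{sec:signing}

We cut each loss into bands according to its value. For dyadic
$k\ge2$, put
\[
 t_{ik}=f_i^{-1}(1/k),\qquad b_{ik}=a_i/t_{ik},\qquad
 \psi_{ik}(w)=\min\{1,(kf_i(t_{ik}|w|)-1)_+\}.
\]
The function $\psi_{ik}$ vanishes on $[-1,1]$ and is $2p$-Lipschitz by
\eqref{eq:growth}. If $F(y)\le1$, then
\begin{equation}\label{eq:bands}
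 f_i(|\ip{a_i}y|)=\sum_k\frac1k\,\psi_{ik}(\ip{b_{ik}}y).
\end{equation}
The terms with $k>N^3$ contribute at most $2N^{-2}$ after summing over
$i$, so we consider only $k\le N^3$. By \eqref{eq:growth}, the vector
$w=(\ip{b_{ik}}y)_i$ satisfies
\begin{equation}\label{eq:bandtail}
 \sum_i\min\{1,|w_i|\}^p\le k,\qquad\norm w_\infty\le k^{1/\theta}.
\end{equation}
For a set $\mathcal K\subseteq\{F\le1\}$, let $\mathcal Y_k$ be the set
of these vectors for $y\in\mathcal K$. Say that band $k$ has
\emph{complexity} $P_k\ge1$ if, for each dyadic $\eta\in[1/k,1/2]$, the
set $\mathcal Y_k$ has an explicit local $\eta$-net of price
$P_k\eta^{-2}$ and width $k^{O(1)}$.

\begin{lemma}[Bands inside an ellipsoid]\label{lem:ellipsoid}
Suppose that in a given Euclidean norm $\mathcal K$ has radius at most
$\sqrt{d_k}$, where $1\le d_k\le k^{O(1)}$, and every $b_{ik}$ has dual
norm at most one. Then band $k$ has complexity $Ck^\gamma d_k$.
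\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:nets} to $3y/\eta$, with $d=9d_k\eta^{-2}$. By
\eqref{eq:bandtail}, its second parameter may be taken to be a fixed
power of $k$. Use a correspondingly smaller exponent $\gamma$ there.
\end{proof}

\begin{proposition}[All bands at once]\label{prop:chain}
Given bands of complexities $P_k$, polynomial work suffices to find,
with failure probability at most $1/(7N)$, signs such that
\[
 \Bigl|\sum_i\chi_i\psi_{ik}(w_i)\Bigr|\le C\sqrt{kP_k}\,\log^2k
 \qquad\text{for all these $k$ and all }w\in\mathcal Y_k.
\]
\end{proposition}
\begin{proof}
Order the members of each net. A subfamily decodes to the vector whose
$i$th entry is taken from its first member that is nonzero at $i$, and
is zero if there is none. Fix $k$ and $w$. Let $w^\eta$ be decoded from
a cover of $w$ at accuracy $\eta$, and use the empty net for $\eta=1$.
Put
\[
 \Delta^\eta_i=\psi_{ik}(w_i^\eta)-\psi_{ik}(w_i^{2\eta}).
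\]
These entries are $O(\eta)$. They vanish unless $|w_i|\ge1/2$, which
holds for at most $2^pk$ indices. Thus $|\Delta^\eta|=O(\eta\sqrt k)$,
and $\sum_\eta\Delta^\eta$ differs from $(\psi_{ik}(w_i))_i$ by $O(1)$
in $\ell_1$.

Fix $\eta$. Join two members of the nets at accuracies $\eta$ and
$2\eta$ if their supports meet. Every connected set $\mathcal S$ of
members defines a vector $g_{\mathcal S}$ by the decoding and the
formula above. Choose a width bound $W=k^{O(1)}$ with $W\ge k^2$. Give
$g_{\mathcal S}$ the price
$q_{\mathcal S}=\sum_{g\in\mathcal S}(q_g+\log(2eW))$.

The sum of $e^{-q_{\mathcal S}}$ over connected sets whose supports
cover a given index is at most $1/W$. To see this, induct on a bound
for $|\mathcal S|$. Deleting a member $g$ through that index leaves
connected sets attached at distinct points of the support of $g$. The
sum is therefore at most $(eW)^{-1}(1+1/W)^W\le1/W$. Since
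$\sum_kk^{-2}\log_2k\le1$, the vectors $g_{\mathcal S}$ for all $k$
and $\eta$ form one priced family. It is explicit: there are at most
$N^2$ connected sets of price at most $\log N$, and they can be grown
one member at a time.

Apply Corollary~\ref{cor:explicit}. The vector $\Delta^\eta$ is the sum
of the $g_{\mathcal S}$ over the connected components of the two
covers. These vectors have disjoint supports and total price
$O(P_k\eta^{-2}\log k)$. Cauchy--Schwarz gives
$|\ip\chi{\Delta^\eta}|=O(\sqrt{kP_k\log k})$. Sum over the $\log_2k$
accuracies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\gamma<1/2-1/\theta$. If $\delta<N^{-2}$, any signing
has error at most $N\delta\le\sqrt\delta$. Otherwise take
$\mathcal K=\{|y|\le1,\ F(y)\le1\}$. The bands with $k<1/\delta$ vanish
on $\mathcal K$. For $k\ge1/\delta$, condition \eqref{eq:growth} gives
$|b_{ik}|\le(k\delta)^{1/\theta}$. After rescaling the norm,
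Lemma~\ref{lem:ellipsoid} applies with $d_k=(k\delta)^{2/\theta}$. By
\eqref{eq:bands} and Proposition~\ref{prop:chain}, the error is at most
\[
 2N^{-2}+C\sum_{\text{dyadic }k\ge1/\delta}
       k^{-1/2+\gamma}(k\delta)^{1/\theta}
 =O(\delta^{1/2-\gamma}).\qedhere
\]
\end{proof}

\section{Sparsifiers and subspace embeddings}\label{sec:sparse}

For sparsification no Euclidean norm is given, and the losses may be
subquadratic on part of their range. We choose a separate ellipsoid for
each band. The upper exponent $p>2$ then provides the decay.

\begin{lemma}[One halving]\label{lem:halving}
Let $0<\theta\le p$, $p>2$, and $\gamma'>0$. Suppose that
$K=N/n^{p/2}$ is sufficiently large. With polynomial work and failure
probability at most $1/N$, one can find $V\subseteq[N]$ with
$|V|\ge N/2$, and signs on $V$, such that
\[
 \Bigl|\sum_{i\in V}\chi_if_i(|\ip{a_i}y|)\Bigr|\le CK^{-1/2+\gamma'}
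 \qquad\text{whenever }F(y)\le1.
\]
\end{lemma}
\begin{proof}
Work in the span of the $a_i$, take $\mathcal K=\{F\le1\}$, and let
$\gamma>0$ be small. For dyadic $k\in[\sqrt K,N^3]$, write $b_i=b_{ik}$
and put
\[
 \beta=\frac{2nk^\gamma}N,\qquad
 d_k=4\beta N^{1-2/p}k^{2/p}=8k^\gamma(k/K)^{2/p},\qquad
 M=\beta\sum_i\Bigl(\omega_i+\frac1{Nk^{2/\theta}}\Bigr)b_ib_i^\top.
\]
Start with all $\omega_i=1$. While some
$\omega_ib_i^\top M^{-1}b_i>1$, halve that $\omega_i$. Since
$b_i^\top M^{-1}b_i\le Nk^{2/\theta}/\beta$, each weight is halved
$O(\log N)$ times. The matrix $M$ only decreases, so an altered index
ends with $\omega_ib_i^\top M^{-1}b_i>1/2$. These quantities sum to at
most $n/\beta$, so at most $Nk^{-\gamma}$ indices are altered. Let $V$
consist of the indices altered for no $k$. For large $K$ we have
$|V|\ge N/2$.

Use the norm $|y|_M^2=y^\top My$, in which every $\sqrt{\omega_i}\,b_i$
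has dual norm at most one. Put $\widetilde w_i=\sqrt{\omega_i}\,w_i$.
For $y\in\mathcal K$, the bounds \eqref{eq:bandtail} and H\"older's
inequality give
\begin{equation}\label{eq:holder}
 |y|_M^2\le\beta+\beta\sum_i\widetilde w_i^2,\qquad
 \beta\sum_i\min\{1,|w_i|\}^2\le d_k/4,\qquad \beta\le d_k/4.
\end{equation}

Suppose first that $\beta k\le1/2$. At most $k$ indices have $|w_i|>1$,
and each has $|\widetilde w_i|\le|y|_M$. So
$|y|_M^2\le d_k/2+\beta k|y|_M^2$, that is, $|y|_M^2\le d_k$. If
$d_k\ge1$, Lemma~\ref{lem:ellipsoid} shows that the band restricted to
$V$ has complexity $Ck^\gamma d_k$.

Whenever $d_k<1$, we have $k<K$ and $\beta k\le d_k/4$, so the same
estimate applies. Every loss indexed by $V$ is then below $1/k$ on
$\mathcal K$, and all bands up to $k$ vanish on $V$. This is the case
for the least dyadic $k\ge\sqrt K$.

Now suppose that $\beta k>1/2$ and $d_k\ge1$. Since $n\le N^{2/p}$, we
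have $N\le k^{O(1)}$, and an ordinary net will do. Let
$y,y'\in\mathcal K$ satisfy
$\norm{\widetilde w-\widetilde w'}_\infty\le\rho$, where $\rho\ge1$.
Then
\[
 |\widetilde w_i-\widetilde w_i'|
  \le\rho\bigl(\min\{1,|w_i|\}+\min\{1,|w_i'|\}\bigr),
 \qquad\text{so}\qquad |y-y'|_M^2\le4\beta+\rho^2d_k\le2\rho^2d_k.
\]
By the perceptron step, a ball of radius $r$ is covered by
$(2N+1)^{r^2/\eta^2}$ sets on which $\widetilde w$ stays within $\eta$
of a fixed vector. Thus a subset of $\mathcal K$ on which
$\widetilde w$ has $\ell_\infty$ diameter at most $\rho$ splits into
$(2N+1)^{32d_k}$ subsets of diameter at most $\rho/2$. Start at
$\rho=2k^{1/\theta}$, halve until the diameter is at most one, and then
cover at accuracy $\eta$. This gives an $\eta$-net with
$\exp(O(d_k\eta^{-2}\log^2k))$ members. Price each at $2+\log N$ plus
the logarithm of their number. No member needs to be listed, and again
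the complexity is at most $Ck^\gamma d_k$.

The condition $d_k\ge1$ forces $k\ge cK^{1-p\gamma}$. Applying
Proposition~\ref{prop:chain} on $V$, we bound the error by
\[
 2N^{-2}+CK^{-1/p}\sum_{\text{dyadic }k\ge cK^{1-p\gamma}}
           k^{-1/2+1/p+2\gamma}\le CK^{-1/2+O(\gamma)}.
\]
Choose $\gamma$ small in terms of $p$ and $\gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Choose $\gamma'>0$ with $(2+\gamma)(1/2-\gamma')=1$, and let $C_0$ be
large. Start with $F_0=F$. While the weighted sum $F_j$ has
$N_j>C_0n^{p/2}\varepsilon^{-2-\gamma}$ terms, apply
Lemma~\ref{lem:halving} to $F_j/2$. Positive weights preserve
\eqref{eq:growth}. Delete the larger sign class in $V$ and double the
weights of the other class. Then $N_{j+1}\le3N_j/4$, and
\[
 |F_{j+1}(y)-F_j(y)|\le C(N_j/n^{p/2})^{-1/2+\gamma'}
 \qquad\text{whenever }F_j(y)\le2.
\]
Read backward from the last round, these bounds decrease geometrically.
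For large $C_0$ their sum is at most $\varepsilon$. By induction, every
$y$ with $F(y)\le1$ has $F_j(y)\le2$ in all rounds, and the claimed
error follows. The failure probabilities sum to at most $4/C_0$.
\end{proof}

One sublevel set determines the associated Luxemburg functional
$\norm y_F=\inf\{\lambda>0:F(y/\lambda)\le1\}$, so the approximation
becomes multiplicative on all of $\R^n$.

\begin{corollary}[Orlicz and $\ell_p$ subspace embeddings]
The reweighted sum $\widetilde F$ of Theorem~\ref{thm:sparse} satisfies
\[
 (1-\varepsilon)^{1/\theta}\norm y_F\le\norm y_{\widetilde F}
 \le(1+\varepsilon)^{1/\theta}\norm y_F\qquad(y\in\R^n).
\]
In particular, for every real $p>2$ and $A\in\R^{N\times n}$, a
randomized algorithm with polynomial work finds a nonnegative diagonal
matrix $D$ with $O(n^{p/2}\varepsilon^{-2-\gamma})$ nonzero entries
such that
\[
 (1-\varepsilon)\norm{Ay}_p^p\le\norm{DAy}_p^p
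 \le(1+\varepsilon)\norm{Ay}_p^p\qquad(y\in\R^n).
\]
\end{corollary}
\begin{proof}
If $F(y)=0$, both functionals vanish. Otherwise scale $y$ so that
$F(y)=1$. Then $|\widetilde F(y)-1|\le\varepsilon$, and the lower
growth bound in \eqref{eq:growth} gives both inequalities. For the last
statement take $f_i(t)=t^p$ and $D_{ii}=\lambda_i^{1/p}$.
\end{proof}

\section{AI Usage}
This manuscript, including its proofs, was produced by an AI system.
The arguments have not been refereed or checked in a proof assistant.

\end{document}
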